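# PRO-$p$ GROUPS OF DEFICIENCY AT LEAST TWO ARE LARGE

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the pro-$p$ version of the Baumslag–Pride theorem: a pro-$p$ group with at least two more generators than relators has an open subgroup that maps onto a non-abelian free pro-$p$ group. The same holds for every finitely generated pro-$p$ group in which the first Betti number of each open subgroup is at least a fixed positive multiple of its index. The proof produces a tower of cyclic covers in which first homology grows linearly and second homology stays bounded, and turns this imbalance into a map onto a free product of cyclic groups. It follows that any number field that is not totally real has a finite $p$-extension admitting a non-abelian free pro-$p$ extension, both unramified outside $p$.

## 1. Introduction

A basic theorem of combinatorial group theory, due to Baumslag and Pride [3], says that a group with at least two more generators than relators has a finite index subgroup that maps onto a non-abelian free group. It is natural to ask whether this is also true of pro-$p$ groups. Call a pro-$p$ group *large* if some open subgroup maps onto a non-abelian free pro-$p$ group. Groups with few relators occur throughout Galois theory, where one can often count the relators without knowing what they are. As far as we know, the question has remained open even for three generators and one relator. We answer it for every prime $p$.

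**Theorem 3.7.** *Let $G$ be a pro-$p$ group with a pro-$p$ presentation on $d$ generators and $r$ relators, where $d-r\ge 2$. Then $G$ is large.*

Several weaker conclusions were known. Zelmanov [21] showed that Golod–Shafarevich pro-$p$ groups contain non-abelian free pro-$p$ subgroups. Hillman and Schmidt [9], and Grunewald, Jaikin-Zapirain, Pinto and Zalesskii [8], placed strong restrictions on normal subgroups when the deficiency is positive. Bahturin and Olshanskii [2] proved a version of the Baumslag–Pride theorem for restricted Lie algebras, and Lackenby [14] gave largeness criteria that apply to pro-$p$ completions of finitely presented discrete groups.

These proofs of largeness, like that of Howie [10], depend on the relators having finite length. The mechanism is especially clear in Lackenby's treatment of 3-manifolds and 3-orbifolds [13], which is our starting point. He cuts a cyclic cover of high degree along two copies of a surface. The homology of the cover grows linearly, while that of the cut is bounded. The surplus gives a map onto a free product of cyclic groups.

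A pro-$p$ relator is an infinite word, which may wind around every cyclic cover, so there is nowhere to cut. We replace the bounded cut by a bound on the *second homology* of the covers. Much of the work lies in finding a quotient with this property, and in showing that the surplus first homology can be used to remove obstructions. The argument does not need a finite presentation. Write $b_1(U)$ for the $\mathbb Z_p$-rank of the abelianisation of $U$.

**Theorem 3.6.** *Let $G$ be a finitely generated pro-$p$ group. Suppose that there is a constant $c>0$ such that $b_1(U)\ge c\,[G:U]$ for every open subgroup $U$. Then $G$ is large.*

Neither hypothesis can be weakened in the obvious way. The group $\mathbb Z_p^2$ has deficiency one and is not large. Nor can $b_1$ be replaced by the dimension of mod $p$ homology, as is shown by the pro-$p$ completions of the torsion groups of Osin [17] and Schlage-Puchta [18].

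Free pro-$p$ extensions of number fields were studied by Yamagishi [20]. Theorem 3.6 gives an unconditional existence result for them.

**Theorem 3.8.** *Let $k$ be a number field that is not totally real, and let $n\ge2$. Then the maximal pro-$p$ extension of $k$ unramified outside $p$ contains fields $k'\subset k''$ such that $k'/k$ is finite and $k''/k'$ is Galois, with group a free pro-$p$ group of rank $n$.*

The proof borrows several further ideas. Descending through torsion-free abelianisations comes from the work of Cochran and Harvey [5] and Agol [1], and realising an $L^2$-rank exactly by a virtual character comes from Kielak [12]. Freeness is established using Cohn's weak algorithm [6]. We also rely on a theorem of Jaikin-Zapirain and Souza [11], stated as Theorem 3.3.

Throughout, subgroups, submodules and ideals of profinite objects are closed, maps between them are continuous, and generation is topological. The letters $q,q',q_1$ denote powers of $p$. We write $d(U)=\dim H_1(U;\mathbb F_p)$, and $X_U$ for the coinvariants of a module $X$. If $t$ generates a copy of $\mathbb Z_p$, then $T=t-1$ and $\Lambda=\mathbb Z_p[[T]]$. Standard facts about pro-$p$ groups and $\Lambda$-modules are in [16]. By Nakayama's lemma, a finitely generated $\mathbb F_p[[U]]$-module $X$ satisfies
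$$\dim X_{U'}\le [U:U']\dim X_U\quad\text{for all open }U'\le U.\tag{1}$$

## 2. Free-by-cyclic quotients

We begin with a definition that will be used twice. Let $P$ be a normal subgroup of a pro-$p$ group $G$. A *level* of $P$ is an open subgroup of $P$ that is normal in $G$. Suppose that each level $W$ is assigned a subgroup $K(W)\le W$, normal in $G$, such that $W/K(W)$ is torsion-free abelian and $K(W')\le K(W)$ whenever $W'\le W$. We call $W$ *good* if $P/K(W)$ is torsion-free. The two cases are as follows.

* **(A)** $P=G$, and $W/K(W)$ is $W^{\rm ab}$ modulo its $\mathbb Z_p$-torsion.
* **(B)** $G=P\rtimes\langle t\rangle$, and $W/K(W)$ is $W^{\rm ab}$ modulo its $\Lambda$-torsion.

In both cases $G$ will be finitely generated. In case (B), $W^{\rm ab}$ is then a finitely generated $\Lambda$-module. The subgroup $K(W)$ is normal because torsion may be computed over $\mathbb Z_p[[t^q-1]]$, with $t^q$ central in $G/W$.

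This section is devoted to the following result.

**Theorem 2.1.** *Let $G$ be as in Theorem 3.6. Then some open subgroup of $G$ has a quotient $\Gamma=N\rtimes\langle t\rangle$, with $\langle t\rangle\cong\mathbb Z_p$, such that:*

1. *$N$ is a non-trivial free pro-$p$ group;*
2. *$R=\mathbb F_p[[N]]$ has a filtration by $t$-invariant ideals $R=R_0\supset R_1\supset\cdots$, where $R_1$ is the augmentation ideal, $R_iR_j\subset R_{i+j}$ and $\bigcap R_n=0$, and $t$ fixes no non-zero element of $R_n/R_{n+1}$ for $n\ge1$;*
3. *every open subgroup of $N$ contains a good level, in the sense of (B).*

We need three lemmas.

**Lemma 2.2.** *Let $Y$ be the intersection of the good levels of $P$. Then $Y\le K(W)$ for every good $W$, and every open subgroup of $P$ containing $Y$ contains a good level.*

*Proof.* A level $W'$ is good provided that every $g\in P$ with $g^p\in K(W')$ lies in $W'$, since such a $g$ then lies in $K(W')$. It follows that $P$ is good and that the intersection of two good levels is good. It also follows that, if $W$ is good, so is every level between $K(W)$ and $W$. These levels intersect in $K(W)$, which proves the first assertion. The second follows by compactness. $\square$

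**Lemma 2.3.** *Let $E$ be a torsion-free pro-$p$ group with an open normal subgroup $A\cong\mathbb Z_p^d$. Then the rank over $\mathbb F_p[[A]]$ of any finitely generated $\mathbb F_p[[E]]$-module is divisible by $[E:A]$.*

*Proof.* By Serre's theorem [19], $E$ has finite cohomological dimension. So the Noetherian local ring $\mathbb F_p[[E]]$ has finite global dimension [4]. Take a finite free resolution of the module, and form the alternating sum of the ranks. $\square$

The next lemma is a familiar device in Iwasawa theory; compare Monsky [15]. The unit ideal is deemed to have infinite height.

**Lemma 2.4.** *Let $A\cong\mathbb Z_p^d$, let $c\le d$, and let $\mathfrak a$ be an ideal of $\mathbb F_p[[A]]$ of height at least $c$. Then there is a surjection $A\to\mathbb Z_p^c$ under which the image of $\mathfrak a$ has finite codimension in $\mathbb F_p[[\mathbb Z_p^c]]$.*

*Proof.* This is clear if $d=c$, so let $d>c$. For each non-maximal prime $\mathfrak p$ that is minimal over $\mathfrak a$, the subgroup $\{\gamma\in A:\gamma-1\in\mathfrak p\}$ has infinite index, and hence measure zero. Choose $\gamma\in A\setminus A^p$ outside these finitely many subgroups. The ring $\mathbb F_p[[A]]/(\mathfrak a,\gamma-1)$ has dimension at most $d-1-c$. Now apply induction to $A/\langle\gamma\rangle$. $\square$

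We first find a cyclic tower in which mod $p$ homology grows as slowly as it does in any tower.

**Proposition 2.5.** *Let $G$ be as in Theorem 3.6. Then some open subgroup of $G$ has a quotient $H=L\rtimes\langle t\rangle$, with $\langle t\rangle\cong\mathbb Z_p$, such that the rank $a$ of $H_1(L;\mathbb F_p)$ over $\mathbb F_p[[T]]$ is positive, and*
$$d(U)-1\ge a\,[H:U]\quad\text{for every open }U\le H.$$

*Proof.* Apply Lemma 2.2 in case (A). If $U$ is open and contains $Y$, then $U$ contains a good level $W$, and every homomorphism $U\to\mathbb Z_p$ kills $K(W)\ge Y$. So $b_1(U/Y)=b_1(U)$, and we may replace $G$ by $G/Y$. Every open subgroup now contains a good level.

Let $M$ be the augmentation ideal of $\mathbb F_p[[G]]$, viewed as a left module. It is finitely generated, and the sequence $0\to M\to\mathbb F_p[[G]]\to\mathbb F_p\to0$ gives
$$\dim M_U=d(U)-1+[G:U].\tag{2}$$

For good $W$, Lemma 2.3 shows that the rank of $M_{K(W)}$ over $\mathbb F_p[[W/K(W)]]$ is $b(W)[G:W]$, where $b(W)$ is a non-negative integer. This rank is at most $\dim M_W$. Choose a good level $H$ for which $b=b(H)$ is least. Any open $U$ contains a good $W$, so (1) gives
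$$\frac{\dim M_U}{[G:U]}\ge\frac{\dim M_W}{[G:W]}\ge b.$$
Thus $d(U)-1\ge(b-1)[G:U]$.

The group $H/K(H)$ is non-trivial by hypothesis. Take a presentation matrix for $M_{K(H)}$ over $\mathbb F_p[[H/K(H)]]$, and apply Lemma 2.4, with $c=1$, to a non-zero minor of largest size. We obtain a surjection $H\to\mathbb Z_p$, with kernel $L$, such that $M_L$ still has rank $b[G:H]$ over $\mathbb F_p[[T]]$. Let $H_q=L\rtimes\langle t^q\rangle$. By (2),
$$a=\lim_{q\to\infty}d(H_q)/q=(b-1)[G:H].$$
This is positive because $d(H_q)\ge b_1(H_q)$. $\square$

*Proof of Theorem 2.1.* Let $H$, $L$ and $a$ be as in Proposition 2.5. From now on, $M$ is the augmentation ideal of $\mathbb F_p[[H]]$. Let $S=\mathbb F_p[[L]]$, with augmentation $\varepsilon$ and augmentation ideal $I$. Write $\sigma(f)=tft^{-1}$.

*Step 1: derivations.* Choose $y_1,\dots,y_a\in L$ whose classes form a basis of $H_1(L;\mathbb F_p)[1/T]$ over $\mathbb F_p((T))$. The exact sequence
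$$0\to H_1(L;\mathbb F_p)\to M_L\to T\,\mathbb F_p[[T]]\to0$$
shows that
$$t-1,\ y_1-1,\ \dots,\ y_a-1\tag{3}$$
is a basis of $M_L[1/T]$.

Let $W$ be a level of $L$, and choose $q$ so that $t^q$ is central in $H/W$. Let $\Omega_W$ be obtained from $\mathbb F_p[[H/W]]$ by inverting the central element $T^q=t^q-1$. Its elements are uniquely Laurent series $\sum c_kT^k$ with $c_k\in\mathbb F_p[L/W]$. It has dimension $q[L:W]$ over $\mathbb F_p((T^q))$.

We claim that (3) is a basis of the left $\Omega_W$-module $M_W[1/T^q]$. It generates, because the kernel of $\Omega_W\to\mathbb F_p((T))$ is nilpotent. The dimension of the module over $\mathbb F_p((T^q))$ is the limit of $\dim M_U/q'$, where $U=W\rtimes\langle t^{qq'}\rangle$ and $q'\to\infty$. By Proposition 2.5 and (2), this is at least $(a+1)q[L:W]$. The claim follows.

For $f\in I$, write the coefficient of $y_i-1$ in $f$ as
$$\delta_i(f)=\sum_k D_{ik}(f)\,T^k.$$
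The map $\delta_i$ is continuous, since $M$ is finitely generated. These maps are compatible as $W$ varies. In the limit, we obtain continuous left $S$-linear maps $D_{ik}\colon I\to S$, for $1\le i\le a$ and $k\in\mathbb Z$. Extend them to $S$ by setting $D_{ik}(1)=0$. Then each $D=D_{ik}$ satisfies
$$D(fg)=f\,D(g)+\varepsilon(g)\,D(f).\tag{4}$$
Since $\sigma(f)=tf-tft^{-1}(t-1)$, we have $\delta_i(\sigma f)=t\,\delta_i(f)$. In other words,
$$D_{ik}(\sigma f)=\sigma\big(D_{ik}f+D_{i,k-1}f\big).\tag{5}$$

*Step 2: the filtration.* For a word $u$ in the operators $D_{ik}$, let $D_u$ be their composition. Set
$$S_n=\{f\in S:\ \varepsilon(D_uf)=0\text{ for all words }u\text{ of length less than }n\}.$$
Then $S_1=I$ and $D_{ik}S_n\subset S_{n-1}$. By induction, (4) gives $S_iS_j\subset S_{i+j}$, and (5) shows that $S_n$ is $t$-invariant.

Let $\mathfrak n=\bigcap S_n$, and put $R=S/\mathfrak n$, $R_n=S_n/\mathfrak n$ and $B_n=R_n/R_{n+1}$. The $D_{ik}$ descend to $R$, and induce maps $B_n\to B_{n-1}$. By construction, the maps $D_u\colon B_n\to B_0=\mathbb F_p$, for $u$ of length $n$, separate the points of $B_n$.

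Suppose that $n\ge1$ and that $\sigma$ fixes $f\in B_n$. Then (5) gives
$$D_{i,k-1}f=(\sigma^{-1}-1)D_{ik}f\quad\text{in }B_{n-1},\text{ for all }k\in\mathbb Z.$$
So $D_{ik}f$ lies in $(\sigma^{-1}-1)^mB_{n-1}$ for every $m$. These subspaces intersect trivially, since $\sigma$ acts unipotently on each finite quotient module. Hence $f=0$.

*Step 3: $R_1$ is a free right $R$-module.* For $n\ge1$, choose a closed complement $X_n$ in $B_n$ to the subspace $\sum_{0<i<n}B_iB_{n-i}$ of decomposable elements. Multiplication gives a map
$$\mu\colon\bigoplus_{i=1}^nX_i\,\widehat\otimes\,B_{n-i}\to B_n,$$
which is surjective by induction on $n$.

Suppose that $\sum\xi_i$ is a non-zero element of its kernel, and let $i$ be largest with $\xi_i\ne0$. By (4), $D(fg)=fD(g)$ whenever $g$ has positive degree. So, for any word $u$ of length $n-i$,
$$0=(1\otimes D_u)\xi_i+\sum_{j<i}\mu\big((1\otimes D_u)\xi_j\big).$$
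The first term lies in $X_i$ and the others are decomposable. Thus $(1\otimes D_u)\xi_i=0$ for all such $u$. This forces $\xi_i=0$, a contradiction. So $\mu$ is bijective.

Lift each $X_n$ to $R_n$ by a continuous linear section. Multiplication $(\prod X_n)\,\widehat\otimes\,R\to R_1$ is then an isomorphism on associated graded spaces. Both sides are compact and their filtrations are separated, so it is an isomorphism.

*Step 4: $R$ is a group algebra.* By Step 3, the sequence of right $R$-modules
$$0\to\mathfrak n/I\mathfrak n\to I/I\mathfrak n\to R_1\to0$$
splits. Hence $\mathfrak n/(I\mathfrak n+\mathfrak nI)$ injects into $I/I^2=H_1(L;\mathbb F_p)$. Its image is killed by every $\varepsilon D_{ik}$, and so lies in the $T$-torsion submodule. Therefore $\mathfrak n/(I\mathfrak n+\mathfrak nI)$ is finite.

Let $\Delta\colon S\to R\,\widehat\otimes\,R$ be the algebra homomorphism induced by the diagonal of $L$. Give the target the product filtration $\mathcal F_n$, so that
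$$\mathcal F_n/\mathcal F_{n+1}=\bigoplus_i B_i\,\widehat\otimes\,B_{n-i}.$$
For $n\ge1$, this has no non-zero $t$-fixed element. Indeed, in each summand one factor has none, by Step 2, and the other is an inverse limit of finite modules with trivial composition factors.

Now $\Delta(\mathfrak n)\subset\Delta(I)\subset\mathcal F_1$. If $\Delta(\mathfrak n)\subset\mathcal F_n$, then $\Delta(I\mathfrak n+\mathfrak nI)\subset\mathcal F_{n+1}$. So the image of $\mathfrak n$ in $\mathcal F_n/\mathcal F_{n+1}$ is finite and $t$-invariant. It must be zero, as otherwise it would contain a non-zero fixed element. Hence $\Delta(\mathfrak n)=0$.

It follows that the continuous functions $L\to\mathbb F_p$ that annihilate $\mathfrak n$ form a unital algebra. This algebra is invariant under left and right translation, since $\mathfrak n$ is an ideal. It is therefore the algebra of all continuous functions on a quotient group $N$ of $L$. Dually, $R=\mathbb F_p[[N]]$.

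The kernel of $L\to N$ is $t$-invariant, so $\Gamma=N\rtimes\langle t\rangle$ is a quotient of $H$. By Step 3, $H_2(N;\mathbb F_p)=0$, and so $N$ is free. It is non-trivial because $\varepsilon D_{10}(y_1-1)=1$. This proves statements 1 and 2.

*Step 5: good levels.* Let $W$ be a level of $N$, with inverse image $\widetilde W$ in $L$. The formula $\nu\mapsto\delta_i(\nu-1)$ defines a $\Lambda$-linear map $W^{\rm ab}\to\Omega_{\widetilde W}$.

Since $W$ is free, $W^{\rm ab}$ has no $p$-torsion. So each of its $\Lambda$-torsion elements is killed by an element of $\Lambda\setminus p\Lambda$, and such elements act invertibly on $\Omega_{\widetilde W}$. Thus $D_{ik}(\nu-1)$ vanishes in $\mathbb F_p[N/W]$ for all $\nu\in K(W)$.

Let $Y$ be the intersection of the good levels, and let $\mathfrak y$ be the kernel of $R\to\mathbb F_p[[N/Y]]$. By Lemma 2.2, $D_{ik}(\nu-1)\in\mathfrak y$ for all $\nu\in Y$. The elements $\nu-1$ generate $\mathfrak y$ as a left ideal, so every $D_{ik}$ preserves $\mathfrak y$. Hence $\mathfrak y\subset\bigcap R_n=0$, and $Y$ is trivial. Lemma 2.2 now gives statement 3. $\square$

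## 3. Large pro-$p$ groups

The results stated in the introduction will all follow from the next theorem.

**Theorem 3.1.** *Any finitely generated pro-$p$ group $\Gamma=N\rtimes\langle t\rangle$ that satisfies the conclusions of Theorem 2.1 is large.*

Fix such a group. It has cohomological dimension at most two. For the cyclic covers $\Gamma_q=N\rtimes\langle t^q\rangle$, the Hochschild–Serre spectral sequence identifies $H_2(\Gamma_q;\mathbb F_p)$ with the kernel of $T^q$ on $H_1(N;\mathbb F_p)$. The latter module is finitely generated over $\mathbb F_p[[T]]$. So $H_2(\Gamma_q;\mathbb F_p)$ has bounded dimension. This is our substitute for a bounded cut.

In particular, there is a resolution $0\to P_2\to P_1\to P_0\to\mathbb Z_p\to 0$ by finitely generated free left $\mathbb Z_p[[\Gamma]]$-modules. Let $C$ be the cokernel of the dual map $P_1^*\to P_2^*$, and let $\bar C=C/p$. These are right modules.

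For any open $U\le\Gamma$ and any finite left $\mathbb Z_p[[U]]$-module $X$, Shapiro's lemma gives
$$H^2(U;X)=C\otimes_UX,\tag{6}$$
with corestriction corresponding to the natural projection. For a profinite right $\mathbb Z_p[[\Gamma]]$-module $X$,
$$\operatorname{Hom}_\Gamma(C,X)=H_2(\Gamma;X).\tag{7}$$

By (6), $\dim\bar C_{\Gamma_q}$ is bounded. So $\bar C_N$ is finite, and $\bar C$ is finitely generated over $R$. The following criterion says that it is enough to keep second homology bounded in three further directions.

**Proposition 3.2.** *Suppose that some open subgroup $W$ of $N$ maps onto $\mathbb Z_p^3$, with kernel $Y$, and that $\bar C_Y$ is finite. Then $\Gamma$ is large.*

*Proof.* The module $C_Y/p^2$ is finite. Choose an open subgroup $W_1$ of $W$ that contains $Y$ and acts trivially on it. Let $W_2=YW_1^p$. Then $W_1/W_2\cong(\mathbb Z/p)^3$ and $C_{W_2}/p^2=C_Y/p^2$.

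For large $q$, the element $s=t^q$ normalises $W_1$ and $W_2$, and acts trivially on both $W_1/W_2$ and $C_{W_2}/p^2$. Set
$$U_0=W_1\rtimes\langle s\rangle,\qquad U_1=W_1\rtimes\langle s^p\rangle,\qquad U_2=W_2\rtimes\langle s^p\rangle.$$
Then $U_0$ acts trivially on $C_{U_2}/p^2$. By (6), corestriction $H^2(U_1;\mathbb F_p)\to H^2(U_0;\mathbb F_p)$ is an isomorphism. Restriction followed by corestriction is multiplication by $p$. So restriction from $U_0$ to $U_1$ is zero on $H^2(\,\cdot\,;\mathbb F_p)$.

Let $V$ be the free pro-$p$ product of three copies of $\mathbb Z/p$, with lower central series $V=V_1\ge V_2\ge\cdots$. Each $V_n/V_{n+1}$ is elementary abelian. We have a surjection
$$\pi\colon U_0\to W_1/W_2\cong V/V_2,$$
which is still surjective on $U_1$. The obstruction to lifting $\pi|U_1$ to $V/V_3$ is restricted from $H^2(U_0;V_2/V_3)$, and so vanishes.

Suppose that $n\ge2$ and that $\varphi_n\colon U_1\to V/V_{n+1}$ lifts $\pi|U_1$. The group $X=V_n/V_{n+2}$ is abelian, is killed by $p^2$, and is centralised by $V_2$. So $U_1$ acts on it through $U_1/U_2$, with coinvariants $V_n/V_{n+1}$. By (6),
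$$H^2(U_1;X)=(C_{U_2}/p^2)\otimes_{U_1/U_2}X=(C_{U_2}/p^2)\otimes X_{U_1}.$$
Thus $H^2(U_1;X)\to H^2(U_1;V_n/V_{n+1})$ is an isomorphism.

Consider the obstruction to lifting $\varphi_n \bmod V_n$ to $V/V_{n+2}$. It maps to zero under this isomorphism, because $\varphi_n$ exists. So there is a homomorphism $\varphi_{n+1}\colon U_1\to V/V_{n+2}$ that agrees with $\varphi_n$ modulo $V_n$.

These homomorphisms converge to a homomorphism $U_1\to V$. It is surjective, since it is so modulo the Frattini subgroup. Finally, the map $V\to\mathbb Z/p$ that sends each of the three generators to $1$ has free kernel, of rank $2(p-1)\ge2$. $\square$

To verify the criterion, we first show that $\bar C$ is small over $R$. We use the following case of a theorem of Jaikin-Zapirain and Souza. The *inner rank* of a matrix is the least $r$ for which it is the product of a matrix with $r$ columns and a matrix with $r$ rows.

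**Theorem 3.3.** [11] *Let $F$ be a finitely generated free pro-$p$ group, and let $F_1\ge F_2\ge\cdots$ be open normal subgroups with trivial intersection. Let $P$ be a matrix over $\mathbb F_p[[F]]$, and let $r_i$ be the $\mathbb F_p$-rank of the linear map given by its reduction over $\mathbb F_p[F/F_i]$. Then the inner rank of $P$ is $\lim r_i/[F:F_i]$.*

**Proposition 3.4.** *There is an open subgroup $W$ of $N$ with $\dim\bar C_W<[N:W]$.*

*Proof.* Suppose not. Write $\bar C=R^e/J$ as a right $R$-module.

We first show that $J$ lies in a submodule with $e-1$ generators. Let $W$ be open and normal in $N$. As $N$ is free, $N\to N/W$ factors through a finitely generated free quotient $F$. Choose finitely many elements of $J$ that generate its image in $\mathbb F_p[N/W]^e$. Their images are the columns of a matrix $P$ over $\mathbb F_p[[F]]$.

By our supposition, the cokernel of $P$ over each $\mathbb F_p[F/F_i]$ has dimension at least $[F:F_i]$. So $P$ has inner rank at most $e-1$, by Theorem 3.3. Thus there are $e-1$ elements of $R^e$ whose span contains $J$ after reduction modulo $W$. By compactness, a single choice works for all $W$.

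Since $N$ is free, submodules of $R^e$ are free. Let $r\le e-1$ be the least rank of a submodule containing $J$. If $J_1$ and $J_2$ both contain $J$ and have rank $r$, then
$$J_1\oplus J_2\cong(J_1\cap J_2)\oplus(J_1+J_2),$$
and so $J_1+J_2$ has rank $r$. By compactness again, the closure of the union of all such submodules has $r$ generators. So there is a largest one, $J^*$.

Put $X=R^e/J^*\ne0$. Among the finitely presented quotients of $\bar C$ for which $\dim H_0(N;\cdot)-\dim H_1(N;\cdot)$ is greatest, $X$ is the unique smallest. This description is preserved by $t$. So $X$ is a quotient of $\bar C$ as a $\Gamma$-module.

We claim that $X$ is free over $R$. Take a minimal presentation
$$0\to R^{e_1}\to R^{e_0}\to X\to0,$$
and suppose that $e_1>0$. Let $n\ge1$ be largest such that all entries of the presentation matrix lie in $R_n$. Their images span a finite non-zero subspace of $R_n/R_{n+1}$. Any two minimal presentations differ by invertible matrices, so this subspace depends only on the isomorphism type of $X$. It is therefore $t$-invariant, and contains a non-zero fixed element. This contradicts statement 2 of Theorem 2.1, and proves the claim.

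Hence $H_j(N;X)=0$ for $j>0$, and so $H_2(\Gamma;X)=H_2(\mathbb Z_p;X_N)=0$. By (7), there is no non-zero homomorphism $C\to X$. This is the required contradiction. $\square$

The last ingredient is another comparison of a bounded quantity with the degree of a cyclic cover. In its statement, $\mathbb F_p[[\Lambda^b]]$ is the completed group algebra of the additive group $\Lambda^b$.

**Lemma 3.5.** *Let $b\ge1$, and let $\mathfrak a$ be a non-zero $t$-invariant ideal of $\mathbb F_p[[\Lambda^b]]$. Let $A_q=\Lambda^b/(t^q-1)\Lambda^b$. Then the height of the image of $\mathfrak a$ in $\mathbb F_p[[A_q]]$ tends to infinity with $q$.*

*Proof.* The ring $\mathbb F_p[[A_q]]$ is a power series ring in $bq$ variables, which $t$ permutes in $b$ cycles of length $q$. View these variables as coordinates on a vector space $\mathcal V_q$ over $\overline{\mathbb F}_p$. For $q'\le q$, passing to $A_{q'}$ corresponds to restricting to the subspace $\mathcal V_{q'}\subset\mathcal V_q$ fixed by $t^{q'}$.

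We may assume that $\mathfrak a$ is proper. Take a non-zero $f\in\mathfrak a$. The order of vanishing of its image in $\mathbb F_p[[A_q]]$ is eventually a constant $n\ge1$, and we consider only such $q$.

Let $Z_q\subset\mathcal V_q$ be the common zero set of the $t$-translates of the leading form of this image. Let $c_q\ge1$ be its codimension. The height in question is at least $c_q$. Also, $Z_q\cap\mathcal V_{q'}=Z_{q'}$. As these sets are cones, $c_q$ is non-decreasing. Suppose, for a contradiction, that $c_q=c$ for all $q\ge q_1$, where we may take $bq_1>c$.

By Bézout's theorem, the components of $Z_q$ of codimension $c$ have total degree at most $n^c$. Let $\Phi$ be the product of their Chow forms [7, Chapter 3]. This is a non-zero homogeneous polynomial on $\mathcal V_q^c$, of positive total degree at most $cn^c$. It vanishes at $(v_1,\dots,v_c)$ exactly when these vectors are dependent or their span meets one of the components away from $0$. It is $t$-invariant up to a scalar. The scalar is $1$, because $\overline{\mathbb F}_p^{\,\times}$ has no $p$-torsion.

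Choose $q$ with $q/q_1>cn^c$. The group generated by $t^{q_1}$ permutes the coordinates of $\mathcal V_q^c$ in orbits of size $q/q_1$. It therefore fixes no monomial of $\Phi$. So these monomials fall into orbits of size divisible by $p$. The monomials in an orbit have equal coefficients and agree on $\mathcal V_{q_1}^c$. Hence $\Phi$ vanishes on $\mathcal V_{q_1}^c$.

Thus every $c$-dimensional subspace of $\mathcal V_{q_1}$ meets $Z_{q_1}$ away from $0$. This is impossible, since $Z_{q_1}$ has codimension $c$. $\square$

*Proof of Theorem 3.1.* By Proposition 3.4, inequality (1) and statement 3 of Theorem 2.1, there is a good level $W\ne N$ with $\dim\bar C_W<[N:W]$. The group $E=N/K(W)$ is torsion-free, so $A=W/K(W)$ is non-zero. As $A$ is a finitely generated torsion-free $\Lambda$-module, it embeds with finite index in $\Lambda^b$, for some $b\ge1$.

For $q$ such that $t^q$ is central in $\Gamma/W$, let $A(q)=A\cap(t^q-1)\Lambda^b$. This consists of the elements of $A$ that have a $p$-power multiple in $(t^q-1)A$. So it is normal in $E$, and $A/A(q)\cong\mathbb Z_p^{bq}$. The compact sets
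$$\{g\in E\setminus A:\ g^p\in A(q)\}$$
are nested and have empty intersection. So we may choose $q$ such that $E/A(q)$ is torsion-free.

Let $X=\bar C_{K(W)}$. The rank of $X_{A(q)}$ over $\mathbb F_p[[A/A(q)]]$ is at most $\dim\bar C_W<[N:W]$. By Lemma 2.3, it is divisible by $[N:W]$, and hence is zero.

So, given $m$ generators for $X$ over $\mathbb F_p[[A]]$, there are $m$ relations among them whose determinant has non-zero image in $\mathbb F_p[[A/A(q)]]$. Therefore the annihilator $\mathfrak a$ of $X$ in $\mathbb F_p[[A]]$ is non-zero. It is $t$-invariant, as is the ideal that it generates in $\mathbb F_p[[\Lambda^b]]$.

By Lemmas 3.5 and 2.4, there is a surjection $\Lambda^b\to\mathbb Z_p^3$ such that the image of $\mathfrak a$ generates an ideal of finite codimension in $\mathbb F_p[[\mathbb Z_p^3]]$. The image $A'$ of $A$ is open in $\mathbb Z_p^3$, so $A'\cong\mathbb Z_p^3$. Since $\mathbb F_p[[\mathbb Z_p^3]]$ is free of finite rank over $\mathbb F_p[[A']]$, the image of $\mathfrak a$ has finite codimension in $\mathbb F_p[[A']]$.

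Let $Y$ be the kernel of $W\to A'$. Then $\bar C_Y$ is a finitely generated module over a finite ring, and so is finite. By Proposition 3.2, $\Gamma$ is large. $\square$

We can now prove the theorems stated in the introduction.

**Theorem 3.6.** *Let $G$ be a finitely generated pro-$p$ group. Suppose that there is a constant $c>0$ such that $b_1(U)\ge c\,[G:U]$ for every open subgroup $U$. Then $G$ is large.*

*Proof.* By Theorems 2.1 and 3.1, an open subgroup of $G$ has a large quotient. $\square$

**Theorem 3.7.** *Let $G$ be a pro-$p$ group with a pro-$p$ presentation on $d$ generators and $r$ relators, where $d-r\ge 2$. Then $G$ is large.*

*Proof.* An open subgroup $U$ of index $m$ has a presentation with $m(d-1)+1$ generators and $mr$ relators. So $b_1(U)\ge m(d-r-1)+1>m$, and Theorem 3.6 applies. $\square$

**Theorem 3.8.** *Let $k$ be a number field that is not totally real, and let $n\ge2$. Then the maximal pro-$p$ extension of $k$ unramified outside $p$ contains fields $k'\subset k''$ such that $k'/k$ is finite and $k''/k'$ is Galois, with group a free pro-$p$ group of rank $n$.*

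*Proof.* Let $G$ be the Galois group of this maximal extension. We use three consequences of class field theory [16]. The group $G$ is finitely generated. A number field with $r_2$ complex places has at least $r_2+1$ independent $\mathbb Z_p$-extensions. All $\mathbb Z_p$-extensions are unramified outside $p$.

The fixed field of an open subgroup $U$ has at least $[G:U]$ complex places. Hence $b_1(U)>[G:U]$, and $G$ is large by Theorem 3.6. A non-abelian free pro-$p$ group has an open subgroup that maps onto the free pro-$p$ group of rank $n$, and so the same is true of $G$. $\square$

It would be interesting to know whether, for finitely presented pro-$p$ groups, $b_1(U)$ can be replaced by $d(U)$ in Theorem 3.6. The Betti numbers were used only in Proposition 2.5, to find a cyclic tower in which homology grows at the least possible rate. We do not know how to find such a tower from mod $p$ homology alone.
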